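\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{quest}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
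\newcommand{\tX}{\widetilde{X}}

\title{Nonsmoothable cycles with rational coefficients in dimension $4c+4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $c\geq 2$ and $n\geq 4c+4$, we construct a smooth projective complex variety of dimension $n$ carrying an algebraic cohomology class of codimension $c$ that is not a rational combination of classes of smooth subvarieties. By a theorem of Kleiman, no such class exists if $n\leq 2c+1$. Benoist and Voisin had obtained examples with $c=2$ on large Grassmannians by assuming the Hartshorne conjecture. Our results are unconditional.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{The smoothing problem}

Borel and Haefliger \cite[Section 5.17]{BH} raised the problem of writing the class of a codimension $c$ subvariety of a smooth projective complex variety of dimension $n$ as a linear combination of classes of smooth subvarieties. With integral coefficients, this can always be done if $n<2c$, by the work of Koll\'ar and Voisin \cite{KV}. It cannot be done in general: see Hartshorne, Rees and Thomas \cite{HRT}, and the later examples of \cite{Debarre, Benoist, BD}. The obstructions used in these articles are congruences, so they do not bear on the following weaker question.

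\begin{quest}
\label{question}
Let $X$ be a smooth projective complex variety of dimension $n$. Do the classes of its smooth subvarieties of codimension $c$ span the space $H^{2c}(X,\Q)_{\alg}$ of algebraic classes?
\end{quest}

Kleiman \cite[Theorem 5.8]{Kleiman} proved that they do if $n\leq 2c+1$. In the opposite direction, Benoist and Voisin \cite{BV} showed that Hartshorne's conjecture on complete intersections \cite{Hartshorne} would imply a negative answer for $c=2$ on large Grassmannians. They also proved that the symplectic version of Question \ref{question} has a positive answer, which indicates that an obstruction has to use the holomorphic structure.

\subsection{Main results}

We answer Question \ref{question} without any conjectural input, in every codimension $c\geq 2$, and in a dimension which is exactly twice the first one not covered by Kleiman's theorem.

\begin{thm}
\label{main}
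Let $c\geq 2$ and $n\geq 4c+4$. There exists a smooth projective complex variety $X$ of dimension $n$ such that $H^{2c}(X,\Q)_{\alg}$ is not spanned by classes of smooth subvarieties.
\end{thm}

For $c=2$, the proof gives $n\geq 8$. We do not determine the least possible dimension. In particular, for $c\geq 3$, we prove nothing in the range $2c+2\leq n\leq 4c+3$, so we do not reach the bound $n>3c$ that appears in Hartshorne's conjecture.

Let $G(k,m)$ be the Grassmannian of $k$-dimensional subspaces of $\bC^m$, and let $Q$ be its universal quotient bundle. Our construction has the following consequence.

\begin{thm}
\label{grass}
Fix $c\geq 2$, and let $k$ and $m-k$ be large enough. Let $Z\subset G(k,m)$ be a subvariety of codimension $c$ whose singular locus has codimension $>4c+4$ in $G(k,m)$. Then $[Z]$ is a polynomial in $c_1(Q),\dots,c_{c-1}(Q)$.
\end{thm}

For $c=2$ and $Z$ smooth, this says that $[Z]$ is proportional to $c_1(Q)^2$. This is the constraint on cohomology classes that is deduced in \cite{BV} from Hartshorne's conjecture.

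\subsection{Strategy of the proof}

Let $Z\subset X$ be smooth, with normal bundle $N$. In Section \ref{sec1}, we differentiate the Cayley--Hamilton identity for the Atiyah class of $N$. This yields a relation between the Chern classes of $N$ in a coherent cohomology group of the projectivized tangent bundle $\bP(T_Z)$. If these Chern classes extend to $X$, the relation can be pushed forward to $\bP(T_X)$, at the cost of a factor $[Z]^2$. When $X$ is the product of a variety with a vector field and of a surface containing a $(-2)$-curve, it turns into an identity in ordinary cohomology. The formalism is that of Atiyah \cite{Atiyah} and Kapranov \cite{Kapranov}. We also use the vanishing of the trace of an even power of an odd matrix, as in Rosset's proof of the Amitsur--Levitzki theorem \cite{Rosset}.

To extend the Chern classes of $N$, we follow Debarre \cite{Debarre} and Benoist--Debarre \cite{BD} in using a Barth--Lefschetz theorem on a simple abelian variety. We need a version for families with singular fibers, which we derive in Section \ref{sec2} from the generic vanishing theory of Kr\"amer--Weissauer \cite{KW} and Schnell \cite{Schnell}.

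The examples are constructed in Section \ref{sec3}. For $c\geq 3$, they are quotients of $A\times S\times S$ by a free involution, where $A$ is a Jacobian of dimension $4c$ and $S$ is a surface. The nonsmoothable class is obtained from a Weil class on $A$, whose algebraicity is due to Schoen \cite{Schoen}.

\section{A relation between the Chern classes of a normal bundle}
\label{sec1}

All varieties are complex, and cohomology has complex coefficients unless otherwise stated. If $X$ is smooth and projective, we identify the ring $H^*(X)$ with $\bigoplus_{p,q}H^q(X,\Omega^p_X)$. Contraction with a holomorphic vector field $u$ then defines an odd derivation $\iota_u$ of $H^*(X)$. Projective bundles parametrize lines.

\subsection{Statement}
\label{parstatement}

Let $Y$ be a smooth projective variety with a nowhere vanishing holomorphic vector field $u$. Let $S$ be a smooth projective surface with $H^1(S)=0$, and let $E\subset S$ be a smooth rational curve with $E^2=-2$. Fix a trivialization $\sigma$ of the line bundle $K_S|_E$. For $\beta\in H^*(S)$, we view the component $\beta^{2,0}$ as a section of $K_S$, and we define $\lambda(\beta)\in\bC$ by
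$$\beta^{2,0}|_E=\lambda(\beta)\,\sigma.$$
With a class $\alpha\in H^*(Y\times S)$, we associate two classes in $H^*(Y)$, namely
$$\alpha^0:=\alpha|_{Y\times\{\mathrm{pt}\}}\quad\text{and}\quad\alpha^+:=(\mathrm{id}\otimes\lambda)(\alpha).$$
Fix $c\geq 2$, and set $w_j:=\frac{(-1)^j}{(2c-j)(2c-j-1)}$ for $1\leq j\leq c$.

\begin{prop}
\label{relation}
Let $Z\subset Y\times S$ be smooth of pure codimension $c$. Assume that the Chern classes of its normal bundle are the restrictions of classes $\gamma_j\in H^{2j}(Y\times S)$, with $\gamma_c=[Z]$. Let $\nu_k$ be the $k$-th Newton polynomial in $\gamma_1,\dots,\gamma_c$. Then
\begin{equation}
\label{eqrelation}
([Z]^0)^2\cdot\sum_{j=1}^c w_j\,\iota_u(\gamma_j^0)\,\nu_{2c-j}^+=0\quad\text{in }H^*(Y).
\end{equation}
\end{prop}

\subsection{Atiyah classes}

For a vector bundle $F$ on a smooth projective variety $X$, set
$$\bH(X,F):=\bigoplus_{p,q}H^q(X,\Omega_X^p\otimes F).$$
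We compute these groups with Dolbeault forms, and the parity of a class is that of $p+q$. The Atiyah class $a_F\in H^1(X,\Omega_X\otimes\End\,F)$ is represented by $\frac{i}{2\pi}\Theta$, where $\Theta$ is the curvature of a Chern connection $\nabla$ on $F$. The Chern classes of $F$ are the components of $\det(1+a_F)$, and their Newton polynomials are $\nu_k(F)=\tr(a_F^k)$.

\begin{lem}
\label{kill}
One has $a_F\cdot\beta=0$ for all $\beta\in\bH(X,F)$.
\end{lem}

\begin{proof}
If $\beta$ is a $\bar\partial$-closed $F$-valued form, then $\Theta\wedge\beta=\bar\partial(\nabla^{1,0}\beta)$.
\end{proof}

We regard sections of $\Sym\,\Omega_X=\bigoplus_m\Sym^m\Omega_X$ as polynomial functions of a tangent vector $\xi$. Contraction of forms with $\xi$ anticommutes with $\bar\partial$, and induces maps
$$\kappa:H^q(X,\Omega_X^p\otimes\Sym^m\Omega_X\otimes F)\to H^q(X,\Omega_X^{p-1}\otimes\Sym^{m+1}\Omega_X\otimes F).$$
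Set $R_X:=\kappa(a_{T_X}\xi)\in H^1(X,\Sym^2\Omega_X\otimes T_X)$, and let $\iota_R$ denote contraction of forms with $R_X$. In local coordinates,
$$\kappa=\sum_k\xi^k\,\iota_{\partial/\partial z^k}\quad\text{and}\quad\iota_R=\sum_kR_X^k\wedge\iota_{\partial/\partial z^k}.$$
The operator $\kappa$ is an odd derivation, $\iota_R$ is an even derivation, and both commute with traces. We set
$$\delta:=\kappa\circ\iota_R:H^*(X)\to\bH(X,\Sym^3\Omega_X).$$

\begin{lem}
\label{functorial}
The operators $\kappa$ and $\delta$ commute with pull-back by any morphism $f:Z\to X$ of smooth projective varieties.
\end{lem}

\begin{proof}
This is clear for $\kappa$. Lemma \ref{kill}, applied to the section $df$ of $\Omega_Z\otimes f^*T_X$, gives $f^*a_{T_X}\circ df=df\circ a_{T_Z}$. Hence $f^*R_X=df(R_Z)$ in $H^1(Z,\Sym^2\Omega_Z\otimes f^*T_X)$, so that $\iota_R$ also commutes with $f^*$.
\end{proof}

\subsection{An identity on the projectivized tangent bundle}

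Pull-back to $\bP(T_X)$ defines a ring morphism
\begin{equation}
\label{pullback}
\bH(X,\Sym\,\Omega_X)\to\bigoplus_{m\geq 0}\bH(\bP(T_X),\cO(m)),
\end{equation}
which we omit from the notation. Set $\ell:=c_1(\cO(1))$. Lemma \ref{kill} shows that
\begin{equation}
\label{lkills}
\ell\cdot\bH(\bP(T_X),\cO(m))=0\quad\text{for }m\neq 0.
\end{equation}

\begin{lem}
\label{identity}
Let $N$ be a vector bundle of rank $c$ on a smooth projective variety $Z$. Then
$$\sum_{j=1}^cw_j\,\kappa(c_j(N))\,\delta(\nu_{2c-j}(N))=0\quad\text{in }\bH(\bP(T_Z),\cO(4)).$$
\end{lem}

\begin{proof}
Set $a:=a_N$ and $b:=\kappa(a)\in H^1(Z,\Sym^1\Omega_Z\otimes\End\,N)$. The class $a$ is even, the class $b=b(\xi)$ is odd, and $\kappa(b)=0$. Lemma \ref{kill} applied to $b$ reads
$$ab-ba=b(a_{T_Z}\xi).$$
Applying $\kappa$ to this equality gives $2b^2=\iota_R(a)$. Therefore $\iota_R\,\tr(a^k)=2k\,\tr(a^{k-1}b^2)$, and
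\begin{equation}
\label{deltanu}
\delta(\nu_k(N))=2k\sum_{r+s=k-2}\tr(a^rba^sb^2).
\end{equation}
Applying $\kappa$ to the Cayley--Hamilton identity $\sum_j(-1)^jc_j(N)a^{c-j}=0$ gives
\begin{equation}
\label{CH}
\sum_{j=1}^c(-1)^j\kappa(c_j(N))\,a^{c-j}+\sum_{j=0}^{c-1}(-1)^jc_j(N)\sum_{r+s=c-j-1}a^rba^s=0.
\end{equation}

We now pull everything back to $\bP(T_Z)$. There, $b$ is a class with values in $(\End\,N)(1)$, and Lemma \ref{kill} gives $ab-ba=-\ell\, b$. In view of (\ref{lkills}), the letters $a$ and $b$ may be commuted inside the trace of any word in $a$ and $b$. Thus (\ref{deltanu}) becomes
\begin{equation}
\label{deltanu2}
\delta(\nu_k(N))=2k(k-1)\,\tr(a^{k-2}b^3).
\end{equation}
Moreover, since $b$ and $a^kb^3$ are both odd, one has
$$\tr(a^kb^4)=-\tr(ba^kb^3)=-\tr(a^kb^4),$$
so that $\tr(a^kb^4)=0$. Multiply (\ref{CH}) on the right by $a^{c-2}b^3$ and take the trace. The second sum disappears, and what remains is
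$$\sum_{j=1}^c(-1)^j\kappa(c_j(N))\,\tr(a^{2c-j-2}b^3)=0.$$
By (\ref{deltanu2}), this is the required identity.
\end{proof}

\subsection{Proof of Proposition \ref{relation}}

The curve $E$ is used through the next lemma, in which $\eta$ denotes a variable tangent vector to $S$.

\begin{lem}
\label{nonzero}
The class $r:=\sigma(R_S(\eta),\eta)\in H^1(E,\Sym^3\Omega_S|_E)$ is nonzero.
\end{lem}

\begin{proof}
There is an exact sequence
$$0\to\Omega_S\to\Sym^2\Omega_S\otimes T_S\to\Sym^3\Omega_S\otimes\det T_S\to 0,$$
whose maps are $\theta\mapsto\theta(\eta)\eta$ and $R\mapsto R(\eta)\wedge\eta$. If $r=0$, then $R_S|_E=\theta(\eta)\eta$ for some $\theta\in H^1(E,\Omega_S|_E)$.

The class $a_{T_S}\in H^1(S,\Omega_S\otimes\Omega_S\otimes T_S)$ is symmetric in its first two factors, as one sees by using a K\"ahler metric. It is therefore obtained from $R_S$ by polarization. Taking traces, we find that $\theta$ is a multiple of the image of $c_1(T_S)$ in $H^1(E,\Omega_S|_E)$. This group injects into $H^1(E,\Omega_E)$, because the conormal bundle of $E$ is $\cO(2)$. Since $K_S\cdot E=0$, we get $\theta=0$. Hence the Atiyah class of $T_S|_E$ vanishes. A bundle on $\bP^1$ with a holomorphic connection is trivial, whereas $T_S|_E$ contains $T_E=\cO(2)$. This is a contradiction.
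\end{proof}

Set $X:=Y\times S$, let $N$ be the normal bundle of $Z$, and consider the class
$$\beta:=\sum_{j=1}^cw_j\,\kappa(\gamma_j)\,\delta(\nu_{2c-j})\in\bH(\bP(T_X),\cO(4)).$$
By Lemmas \ref{functorial} and \ref{identity}, it restricts to zero on $\bP(T_Z)$. For all $\beta'\in\bH(\bP(T_X),\cO(-4))$, we thus have
$$\int_{\bP(T_X)}[\bP(T_Z)]\,\beta\,\beta'=\int_{\bP(T_Z)}\beta\,\beta'=0,$$
and Serre duality gives $[\bP(T_Z)]\,\beta=0$. The subvariety $\bP(T_Z)$ of $\bP(T_X|_Z)$ is the zero locus of the natural map $\cO(-1)\to N$. Its class in $\bP(T_X)$ is therefore
$$[Z]\,(\ell^c+\gamma_1\ell^{c-1}+\dots+\gamma_c).$$
Using (\ref{lkills}) and $\gamma_c=[Z]$, we obtain
\begin{equation}
\label{pushed}
[Z]^2\,\beta=0\quad\text{in }\bH(\bP(T_X),\cO(4)).
\end{equation}

Set $F:=\cO_E\oplus T_S|_E$. The formula $(s,\eta)\mapsto su+\eta$ defines a morphism $Y\times\bP(F)\to\bP(T_X)$. Pulling back by this morphism, and projecting $\Omega^p_{Y\times\bP(F)}$ onto $\Omega_Y^p$, we get a ring morphism
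$$\rho:\bigoplus_{m\geq 0}\bH(\bP(T_X),\cO(m))\to\bigoplus_{m\geq 0}H^*(Y)\otimes H^*(\bP(F),\cO(m))=H^*(Y)\otimes H^*(E,\Sym\,F^*).$$
On forms, the composition of $\rho$ with (\ref{pullback}) consists in substituting $\xi=su+\eta$, restricting to $Y\times E$, and discarding all terms that involve a holomorphic differential from $S$. Let $I$ be the ideal $H^*(Y)\otimes H^1(E,\Sym\,F^*)$. As $E$ is a curve, $I^2=0$. We claim that, for $\alpha\in H^*(X)$ of even degree,
\begin{equation}
\label{rho}
\rho(\alpha)\equiv\alpha^0\ \ (\mathrm{mod}\ I),\qquad\rho(\kappa\alpha)\equiv\iota_u(\alpha^0)\otimes s\ \ (\mathrm{mod}\ I),\qquad\rho(\delta\alpha)=\alpha^+\otimes r.
\end{equation}

To check this, we may assume that $\alpha\in H^*(Y)\otimes H^{p,q}(S)$. Modulo $I$, the classes $\rho(\alpha)$ and $\rho(\kappa\alpha)$ vanish unless $q=0$ and $p\leq 1$. Since $H^{1,0}(S)=0$, only the case $p=q=0$ remains, and the first two formulas follow. For the third one, note that
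$$R_X(su+\eta)=s^2R_Y(u)+R_S(\eta),$$
and that $R_Y(u)=\iota_u(a_{T_Y}u)=0$ by Lemma \ref{kill}. Contraction with $R_S$ raises $q$ by one and lowers $p$ by one. Hence $\rho(\delta\alpha)=0$ unless $q=0$ and $p\geq 1$, that is, unless $(p,q)=(2,0)$. In that case, the formula holds by the definitions of $\lambda$ and $r$.

Applying $\rho$ to (\ref{pushed}), and using (\ref{rho}) and $I^2=0$, we see that the tensor product of the left side of (\ref{eqrelation}) with $sr\in H^1(E,\Sym^4F^*)$ vanishes. As $sr\neq 0$ by Lemma \ref{nonzero}, Proposition \ref{relation} is proved.\qed

\section{A Barth--Lefschetz theorem in families}
\label{sec2}

Let $A$ be a simple abelian variety of dimension $g$. We use the following two facts on a perverse sheaf $P$ on $A$.
\begin{enumerate}[(a)]
\item\label{GV} If $L$ is a general rank one local system, then $H^i(A,P\otimes L)=0$ for $i\neq 0$. In particular, $\chi(P)=\dim H^0(A,P\otimes L)\geq 0$. See \cite[Theorem 1.1]{KW} or \cite[Corollary 7.5]{Schnell}.
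\item\label{chi} If $\chi(P)=0$, then $P[-g]$ is a local system. For $P$ simple, this is \cite[Proposition 10.1]{KW} or \cite[Theorem 7.6]{Schnell}, because $A$ is simple. The general case follows, since $\chi$ is additive and nonnegative.
\end{enumerate}

For smooth subvarieties, the next statement is contained in a theorem of Sommese \cite{Sommese}.

\begin{prop}
\label{BL}
Let $F\subset A$ be a nonempty closed algebraic subset which is locally the zero set of $c\geq 1$ regular functions. Then $H^k(A,F)=0$ for $k\leq g-2c$.
\end{prop}

\begin{proof}
Let $j:U\to A$ be the inclusion of the complement of $F$. Locally on $A$, the set $U$ is a union of $c$ principal open subsets. Extension by zero along an affine open immersion preserves perversity. The \v{C}ech resolution therefore shows that $j_!\bC_U$ is concentrated in perverse degrees $\geq g-c+1$. It follows that $\bC_F$ is concentrated in perverse degrees $\geq g-c$.

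Let $d:A\times A\to A$ be the difference map, and set $K:=Rd_*(j_!\bC_U\boxtimes\bC_F)$. For any rank one local system $L$, the K\"unneth formula gives
\begin{equation}
\label{kunneth}
H^*(A,K\otimes L)=H^*(A,j_!\bC_U\otimes L)\otimes H^*(A,\bC_F\otimes L^{-1}).
\end{equation}
Take $L$ general. By \ref{GV}, the right side vanishes in degrees $<m:=2g-2c+1$, while the degree $i$ part of the left side has dimension $\chi({}^p\mathcal{H}^i(K))$. By \ref{chi}, the complex ${}^p\mathcal{H}^i(K)[-g]$ is a local system for all $i<m$. On the other hand, the ordinary cohomology sheaves of ${}^p\tau_{\geq m}K$ vanish in degrees $<m-g$. Consequently, $\mathcal{H}^k(K)$ is a local system for $k\leq g-2c$.

The stalk of $K$ at the origin is $R\Gamma(A,j_!\bC_U\otimes\bC_F)=0$. These local systems are thus zero, and $H^k(A,K)=0$ for $k\leq g-2c$. Now apply (\ref{kunneth}) with $L$ trivial. Since $H^0(F)\neq 0$, the group $H^k(A,F)=H^k(A,j_!\bC_U)$ vanishes for $k\leq g-2c$.
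\end{proof}

\begin{cor}
\label{BLfamily}
Let $T$ be a smooth projective variety, and let $Z\subset A\times T$ be smooth of pure codimension $c$. If $Z$ surjects onto $T$, the restriction map $H^k(A\times T)\to H^k(Z)$ is bijective for $k<g-2c$.
\end{cor}

\begin{proof}
Proposition \ref{BL} applies to every fiber of $Z\to T$. By proper base change and the Leray spectral sequence, $H^k(A\times T,Z)=0$ for $k\leq g-2c$.
\end{proof}

\section{Construction of nonsmoothable classes}
\label{sec3}

\subsection{Statement}

We shall prove the following more precise result.

\begin{prop}
\label{example}
Let $c\geq 2$. There exist a smooth projective variety $X$, of dimension $8$ if $c=2$ and $4c+4$ if $c\geq 3$, and a linear form $\mu:H^{2c}(X)\to\bC$ such that:
\begin{enumerate}[\upshape(i)]
\item\label{i} $\mu$ is nonzero on $H^{2c}(X,\Q)_{\alg}$;
\item\label{ii} $\mu$ vanishes on the product of any two Hodge classes of positive degree;
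\item\label{iii} $\mu$ vanishes on the class of any smooth subvariety of codimension $c$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Choose an algebraic class $\alpha$ on $X$ with $\mu(\alpha)\neq 0$. Assume that its pull-back to $X\times\bP^{n-\dim X}$ is a combination of classes of smooth subvarieties. By generic smoothness, restricting to a general fiber $X\times\{t\}$ expresses $\alpha$ in the same way. This contradicts \ref{iii}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grass}]
We use Kleiman's reduction to Grassmannians \cite{Kleiman}. Modulo products of algebraic classes of positive degree, $H^{2c}(X,\Q)_{\alg}$ is spanned by the classes $c_c(\cE)$ of vector bundles $\cE$, and twisting $\cE$ by a line bundle does not change $c_c(\cE)$. By \ref{i} and \ref{ii}, there is a globally generated bundle $\cE$ with $\mu(c_c(\cE))\neq 0$. We may add trivial summands to $\cE$, and redundant sections to a generating set. Hence, whenever $k$ and $m-k$ are large enough, there is a morphism $f:X\to G(k,m)$ with $\mu(f^*c_c(Q))\neq 0$.

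Let $Z$ be as in the theorem. Write $[Z]=x\,c_c(Q)+y$, where $x\in\Q$ and $y$ is a polynomial in the lower Chern classes of $Q$. By \cite{Kleiman2}, the image of $f$ avoids the singular locus of a general translate of $Z$, and $f$ is transverse to this translate. So $\mu(f^*[Z])=0$ by \ref{iii}. As $\mu(f^*y)=0$ by \ref{ii}, we conclude that $x=0$.
\end{proof}

\subsection{A Jacobian of Weil type}

Let $P_0,P_1\in\bC[x]$ be very general polynomials of degree $c+1$. Let $C$ be the smooth projective curve with equation
$$y^5=P_0(x)/P_1(x).$$
It has genus $4c$. Let $A$ be its Jacobian, so that $H^*(A)=\bigwedge H^1(C)$. Fix a primitive fifth root of unity $\zeta$, and let $\psi$ be the automorphism $y\mapsto\zeta y$ of $C$. Then
$$H^1(C)=H_1\oplus H_{-1}\oplus H_2\oplus H_{-2},$$
where $H_j$ is the $\zeta^j$-eigenspace of $\psi^*$, indices being taken modulo $5$. Each $H_j$ has dimension $2c$, and $H_{-j}$ is both conjugate and dual to $H_j$. For $1\leq j\leq 4$, one has
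\begin{equation}
\label{forms}
H_j^{1,0}=\Big\{q(x)\,\frac{y^j\,dx}{P_0(x)}\ :\ \deg q\leq c-1\Big\}.
\end{equation}

We rely on two known results. The first one is \cite[Theorem A]{MN}. It applies to the family of curves $y^d=\prod_{i=1}^N(x-b_i)^{k_i}$, with $d\geq 3$ prime and $0<k_i<d$, as soon as the eigenspaces have dimension $\geq 3$ and the fractional parts satisfy $1<\sum_i\{kk_i/d\}<N-1$ for all $k$ prime to $d$. It asserts that the connected algebraic monodromy group is then the product of the special unitary groups of the eigenspaces, one for each conjugate pair. In our case, $d=5$, $N=2c+2$, half of the $k_i$ equal $1$ and the others equal $4$, so these sums all equal $c+1$. The complexified group is thus
$$\Gamma:=\SL(H_1)\times\SL(H_2).$$
Since $C$ is very general, $\Gamma$ fixes all Hodge classes in the tensor powers of $H^1(C)$ (see \cite[Proposition 7.5]{Deligne}). The four representations $H_j$ of $\Gamma$ are irreducible and pairwise nonisomorphic. It follows that $\End(A)\otimes\Q=\Q(\zeta)$, and hence that $A$ is simple.

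The second result is due to Schoen \cite[Theorem 2.0 and Corollary 3.1]{Schoen}: for a cyclic cover whose branching exponents can be grouped into pairs of opposite residues, the top exterior powers of the primitive eigenspaces lie in the complex span of the algebraic classes. In our case:
\begin{equation}
\label{weil}
\textstyle\bigwedge^{2c}H_1\subset H^{2c}(A,\Q)_{\alg}\otimes\bC.
\end{equation}

Let $p_1,\dots,p_c\in C$ be points lying over $c$ distinct roots of $P_0$. At these points, $y$ is a local coordinate and $y^jdx/P_0(x)$ vanishes to order $j-1$. By (\ref{forms}), there is a basis $e_1,\dots,e_c$ of $H_1^{1,0}$ such that $e_i$ vanishes at $p_k$ if and only if $k\neq i$. Let $e_{c+1},\dots,e_{2c}$ be a basis of $H_1^{0,1}$, and let $e_1^*,\dots,e_{2c}^*$ be the dual basis of $H_{-1}$. Set
$$\theta_i:=e_i\ \text{ if }i\leq c,\qquad\theta_i:=e_i^*\ \text{ if }i>c.$$
The $\theta_i$ form a basis of $H_1^{1,0}\oplus H_{-1}^{1,0}$, and the remaining $e_i$ and $e_i^*$ have type $(0,1)$. We let $u_1,\dots,u_{2c}$ be the invariant vector fields on $A$ that are dual to the $\theta_i$ and killed by $H_2^{1,0}\oplus H_{-2}^{1,0}$.

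\subsection{The variety $X$ and the linear form $\mu$}
\label{parX}

In \S\ref{parX} and \S\ref{parproof}, we assume that $c\geq 3$.

Let $S$ be the minimal resolution of the quotient of $C\times C$ by the automorphism $(\psi,\psi^{-1})$. Then $H^1(S)=0$, and $H^2(S)$ is the direct sum of $\bigoplus_jH_j\otimes H_j$ and of a space spanned by divisor classes. We let $\Gamma$ act trivially on the latter space, on $H^0(S)$ and on $H^4(S)$. Let $\lambda_+$ and $\lambda_-$ be the linear forms on $H^*(S)$ giving the coefficients of $e_1\otimes e_2$ and of $e_1^*\otimes e_2^*$ respectively.

The image of $(p_1,p_2)$ in the quotient is a singular point of type $A_4$. Let $E\subset S$ be one of the $(-2)$-curves over it. The form $dy_1\wedge dy_2$ descends to a generator of $K_S$ near $E$. The linear form $\lambda$ of \S\ref{parstatement} is therefore given by evaluating holomorphic $2$-forms at $(p_1,p_2)$. The forms in $H_j^{1,0}$ vanish at $p_1$ if $j\neq 1$. By our choice of the $e_i$, and after rescaling $\sigma$, we thus have
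\begin{equation}
\label{lambda}
\lambda=\lambda_+.
\end{equation}

Set $\tX:=A\times S\times S$. Choose a point $x_0\in A$ of order $2$, and consider the fixed point free involution
$$\tau(x,s_1,s_2):=(x+x_0,s_2,s_1).$$
The quotient $X:=\tX/\tau$ is smooth and projective of dimension $4c+4$.

We shall compute in a quotient of $H^*(\tX)$. Set $V:=\langle e_3,\dots,e_{2c}\rangle$, $V^*:=\langle e_3^*,\dots,e_{2c}^*\rangle$ and $\Lambda:=\bigwedge(H_2\oplus H_{-2})$. Consider the graded algebra
$$B:=\Lambda\otimes{\textstyle\bigwedge}(V\oplus V^*)\otimes\bC[\eps_+,\eps_-]/(\eps_+^2,\eps_-^2),\qquad\deg\eps_\pm=2.$$
We define a ring morphism $\varphi:H^*(\tX)\to B$ as follows. On $H^*(A)$, it is the quotient by $e_1,e_2,e_1^*,e_2^*$. It sends a class $\beta$ of positive degree on the first copy of $S$ to $\lambda_+(\beta)\eps_+$, and one on the second copy to $\lambda_-(\beta)\eps_-$. Set
$$h:=\sum_{i=3}^{2c}e_ie_i^*,\qquad\omega_+:=e_3\cdots e_{2c},\qquad\omega_-:=e_3^*\cdots e_{2c}^*,$$
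and let $B'\subset B$ be the subalgebra generated by $\Lambda$, $h$ and $\eps_+\eps_-$. For $\alpha\in H^{2c}(\tX)$, let $\mu_\pm(\alpha)$ be the coefficient of the monomial $\eps_\pm\omega_\pm$ in $\varphi(\alpha)$. We define $\mu$ to be the composition of $\mu_+$ with the pull-back $H^{2c}(X)\to H^{2c}(\tX)$.

\begin{lem}
\label{hodge}
Let $\alpha\in H^{2j}(\tX,\Q)$ be a Hodge class.
\begin{enumerate}[\upshape(1)]
\item The element $\varphi(\alpha)$ is invariant under $\SL(V)$, acting trivially on $\Lambda$ and on $\eps_\pm$.
\item If $j<c$, then $\varphi(\alpha)\in B'$. If $j=c$, then $\varphi(\alpha)\in B'+\mu_+(\alpha)\eps_+\omega_++\mu_-(\alpha)\eps_-\omega_-$.
\item If $j=c$, $\tau^*\alpha=\alpha$ and $\mu_+(\alpha)\neq 0$, then $\mu_-(\alpha)\neq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $\GL(V)$ in $\SL(H_1)\subset\Gamma$ by letting it act on $e_1$ by $\det^{-1}$ and trivially on $e_2$. Then $\varphi$ is $\GL(V)$-equivariant, provided $\GL(V)$ acts on $\eps_\pm$ by $\det^{\mp 1}$. As $\Gamma$ fixes $\alpha$, the element $\varphi(\alpha)$ is $\GL(V)$-invariant. This proves (1). By Schur's lemma, the $\SL(V)$-invariants of $\bigwedge(V\oplus V^*)$ are spanned by the powers of $h$, which are fixed by $\GL(V)$, and by $\omega_\pm$, on which it acts by $\det^{\pm1}$. Hence
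$$B^{\GL(V)}=B'\oplus\Lambda\,\eps_+\omega_+\oplus\Lambda\,\eps_-\omega_-.$$
Since $\eps_\pm\omega_\pm$ has degree $2c$, this proves (2).

The numbers $\mu_+(\alpha)$ and $\mu_-(\alpha)$ only depend on the K\"unneth components of $\alpha$ in
$$\textstyle\bigwedge^{2c-2}H_1\otimes(H_1\otimes H_1)\otimes H^0(S)\quad\text{and}\quad\bigwedge^{2c-2}H_{-1}\otimes H^0(S)\otimes(H_{-1}\otimes H_{-1}).$$
In each of these spaces, the $\Gamma$-invariants form a line, namely the image of $\bigwedge^{2c}H_{\pm1}$ under comultiplication, and $\mu_\pm$ is nonzero on this line. The two spaces are exchanged by the composition of $\tau^*$ and complex conjugation. This proves (3).
\end{proof}

\subsection{Proof of Proposition \ref{example} for $c\geq 3$}
\label{parproof}

Assertion \ref{ii} follows from Lemma \ref{hodge} (2).

To prove \ref{i}, pull back $e_1\cdots e_{2c}$ by the sum map $A\times C\times C\to A$, where $C$ is embedded in $A$ by an Abel--Jacobi map. The component in $H^{2c-2}(A)\otimes H^2(C\times C)$ of the resulting class is the image of $e_1\cdots e_{2c}$ in $\bigwedge^{2c-2}H_1\otimes H_1\otimes H_1$ under comultiplication. Push this class forward to $A\times S$, using the graph of the rational map $C\times C\dashrightarrow S$, which acts on $H_1\otimes H_1$ as multiplication by $5$. Then pull it back to $\tX$, using the first copy of $S$. By (\ref{weil}), we obtain a complex combination $\alpha$ of algebraic classes. It satisfies $\mu_+(\alpha)\neq 0$ and $\mu_+(\tau^*\alpha)=0$. The value of $\mu$ on its push-forward to $X$ is $\mu_+(\alpha+\tau^*\alpha)\neq 0$, which proves \ref{i}.

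We turn to \ref{iii}. Let $Z\subset\tX$ be the inverse image of a smooth subvariety of codimension $c$ of $X$, and write $\mu_\pm:=\mu_\pm([Z])$. Assume for contradiction that $\mu_+\neq 0$. Then $\mu_-\neq 0$ by Lemma \ref{hodge} (3).

\vspace{.5em}

1) {\bf The Chern classes of the normal bundle extend to $\tX$.}
Let $D\subset S\times S$ be the image of $Z$. The class $[Z]$ vanishes on $A\times((S\times S)\setminus D)$. If $D\neq S\times S$, the kernel of $H^2(S\times S)\to H^2((S\times S)\setminus D)$ is spanned by divisor classes. The component of $[Z]$ in $H^{2c-2}(A)\otimes H^2(S\times S)$ then lies in $H^{2c-2}(A)\otimes H^{1,1}(S\times S)$, which contradicts $\mu_+\neq 0$.

So $Z$ surjects onto $S\times S$. By Corollary \ref{BLfamily} with $g=4c$, the map $H^k(\tX,\Q)\to H^k(Z,\Q)$ is an isomorphism of Hodge structures for $k<2c$. For $j<c$, the class $c_j(N_{Z/\tX})$ is therefore the restriction of a Hodge class $\gamma_j$ on $\tX$. The same holds for $j=c$ with $\gamma_c:=[Z]$, by the self-intersection formula.

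\vspace{.5em}

2) {\bf A constraint on the general fiber.}
Let $F\subset A$ be a general fiber of $Z\to S\times S$. It is nonempty and smooth of pure codimension $c$. We claim that
\begin{equation}
\label{vanishing}
[F]^2\cdot e_1\cdots e_{2c}\cdot e_1^*\cdots e_{2c}^*=0\quad\text{in }H^*(A).
\end{equation}

We apply Proposition \ref{relation} to the first copy of $S$, with $Y$ the product of $A$ and of the second copy. By (\ref{lambda}), one has $\varphi(\alpha)=\varphi(\alpha^0)+\eps_+\varphi(\alpha^+)$ for all $\alpha\in H^*(\tX)$. Lemma \ref{hodge} (2) provides polynomials $q_j$ with coefficients in $\Lambda$ such that
$$\varphi(\gamma_j^0)=q_j(h)\ \text{ for }j<c,\qquad\varphi(\gamma_c^0)=q_c(h)+\mu_-\eps_-\omega_-.$$
The class $\nu_c$ is the sum of $(-1)^{c-1}c\,\gamma_c$ and of a polynomial in $\gamma_1,\dots,\gamma_{c-1}$. Modulo $\eps_-$, we therefore have
$$\varphi(\nu_c^+)\equiv(-1)^{c-1}c\,\mu_+\omega_+\quad\text{and}\quad\varphi([Z]^0)\equiv\varphi([F]).$$

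For $3\leq i\leq 2c$, the even derivation $D_i:=\theta_i\,\iota_{u_i}$ fixes the monomials that contain $\theta_i$ and kills the other ones. It descends to $B$, where $D_i(h)=e_ie_i^*$. Take $u=u_i$ in (\ref{eqrelation}), multiply by $\theta_i$, and apply $\varphi$. Since $w_c=\frac{(-1)^c}{c(c-1)}$, the result is
\begin{equation}
\label{key}
e_ie_i^*\,W=\frac{\mu_+\mu_-}{c-1}\,\eps_-\,\varphi([F])^2\,D_i(\omega_-)\,\omega_+,
\end{equation}
where
$$W:=\varphi([Z]^0)^2\sum_{j=1}^cw_j\,q_j'(h)\,\varphi(\nu_{2c-j}^+).$$
The element $W$ does not depend on $i$, and it is $\SL(V)$-invariant by Lemma \ref{hodge} (1).

As $c\geq 3$, one has $\theta_3=e_3$, so that $D_3(\omega_-)=0$. Equation (\ref{key}) for $i=3$ thus reads $e_3e_3^*\,W=0$. Acting by the element of $\SL(V)$ that sends $e_3$ to $e_{2c}$ and $e_{2c}$ to $-e_3$, and fixes the other $e_i$, we deduce that $e_{2c}e_{2c}^*\,W=0$. But $\theta_{2c}=e_{2c}^*$, so that $D_{2c}(\omega_-)=\omega_-$. Since $\mu_+\mu_-\neq 0$, equation (\ref{key}) for $i=2c$ gives $\varphi([F])^2\,\omega_-\omega_+=0$. Multiplying by $e_1e_2e_1^*e_2^*$ yields (\ref{vanishing}).

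\vspace{.5em}

3) {\bf The contradiction.}
Consider the holomorphic $2c$-form $\theta:=\theta_1\cdots\theta_{2c}$ on $A$. The class $\theta\bar\theta$ spans the top exterior power of $H_1\oplus H_{-1}$, so (\ref{vanishing}) means that $[F]^2\,\theta\bar\theta=0$.

The bundle $N_{F/A}$ is globally generated. It is ample because $A$ is simple \cite[Proposition 4.1]{Hartshorne2}. Let $F'\subset F$ be the zero locus of a general section. By Sommese's Lefschetz theorem for ample vector bundles \cite[Theorem 7.1.1]{Lazarsfeld}, the map $H^k(F)\to H^k(F')$ is injective for $k\leq\dim F-c=2c$. In particular, $F'$ is nonempty. It is smooth of dimension $2c$, and its class in $A$ is $[F]^2$.

The map $H^{2c}(A)\to H^{2c}(F)$ is also injective, by Proposition \ref{BL}. Hence $\theta|_{F'}$ is a nonzero holomorphic form of top degree, and
$$\int_A[F]^2\,\theta\bar\theta=\int_{F'}\theta\wedge\bar\theta\neq 0.$$
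This contradiction proves \ref{iii}.\qed

\subsection{Proof of Proposition \ref{example} for $c=2$}

In this case, Serre's construction extends the normal bundle itself, and the following lemma replaces Proposition \ref{relation}.

\begin{lem}
\label{rank2}
Let $\cE$ be a rank $2$ vector bundle on a smooth projective variety, and set $\Delta:=c_1(\cE)^2-4c_2(\cE)$. Then $(\iota_w\iota_v\Delta)^2=0$ for all holomorphic vector fields $v$ and $w$.
\end{lem}

\begin{proof}
Let $a$ be the traceless part of $a_{\cE}$, and set $b_v:=\iota_v(a)$. Lemma \ref{kill} gives $ab_v=b_va$. Applying $\iota_w$, we get $b_wb_v=-b_vb_w$, and in particular $b_v^2=0$. By Cayley--Hamilton, $4a^2=\Delta\cdot\mathrm{id}$. Hence $\iota_w\iota_v\Delta\cdot\mathrm{id}=8\,b_wb_v$, and this class has square zero.
\end{proof}

Take $X:=A$, which has dimension $8$. We now set
$$h:=\sum_{i=1}^4e_ie_i^*,\qquad\omega_+:=e_1e_2e_3e_4,\qquad\omega_-:=e_1^*e_2^*e_3^*e_4^*,$$
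and we let $\mu(\alpha)$ be the coefficient of $\omega_+$ in $\alpha\in H^4(A)$. Assertion \ref{i} is (\ref{weil}). By $\Gamma$-invariance, a Hodge class of degree $2$ is a combination of the two components, in $H_1\otimes H_{-1}$ and in $H_2\otimes H_{-2}$, of the principal polarization. This implies \ref{ii}.

Let $Z\subset A$ be a smooth subvariety of codimension $2$. As $A$ is simple, the restriction maps $H^k(A,\Z)\to H^k(Z,\Z)$ are bijective for $k\leq 4$, by \cite[Corollary 3.5 and (3.6.1)]{Sommese}. So $\Pic(A)\simeq\Pic(Z)$, and the ample line bundle $\det N_{Z/A}$ is the restriction of a line bundle $L$ on $A$. Since $c_1(L)\neq 0$ and $A$ is simple, $L$ is nondegenerate. The above description of Hodge classes shows that its index is $0$, $4$ or $8$. Hence $H^2(A,L^{-1})=0$ by the index theorem \cite[\S16]{Mumford}. Serre's construction then produces a rank $2$ vector bundle $\cE$ on $A$ with $c_2(\cE)=[Z]$.

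Let $\Delta$ be as in Lemma \ref{rank2}. We compute modulo the ideal generated by $H_2\oplus H_{-2}$, which is stable under the $\iota_{u_i}$. By $\Gamma$-invariance, one has
$$\Delta\equiv x\,h^2+x_+\omega_++x_-\omega_-$$
for some $x,x_+,x_-\in\bC$, with $x_+=-4\mu([Z])$. For $s\in\bC$, take $v:=u_1+su_3$ and $w:=u_2+su_4$. Then
$$\iota_w\iota_v\Delta\equiv-2x\,(e_1^*-se_3)(e_2^*-se_4)+x_+\,e_3e_4+x_-s^2\,e_1^*e_2^*.$$
The square of the right side is
$$2\,(-2xx_++x_+x_-s^2-2xx_-s^4)\,e_1^*e_2^*e_3e_4.$$
It vanishes for all $s$ by Lemma \ref{rank2}, so $x_+x_-=0$. As $\Delta$ is real, and complex conjugation exchanges the lines spanned by $\omega_+$ and $\omega_-$, both $x_+$ and $x_-$ vanish. Thus $\mu([Z])=0$, which proves \ref{iii}.\qed

\end{document}
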